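# Statistical Difference with Arbitrary Thresholds via the Richardson–Romberg Extrapolation

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the problem of deciding whether two distributions, sampled by circuits of size $n$, are at statistical distance at least $\alpha$ or at most $\beta$. Earlier work gives statistical zero-knowledge proofs for this problem when $\beta<\alpha^2$ and leaves the remaining thresholds open, even when they are constants. We show that the answer is governed by
$$\kappa=\frac{\beta(1-\alpha)}{\alpha(\alpha-\beta)},$$
in terms of which the classical condition reads $\kappa<1$. For an inverse-polynomial gap $\alpha-\beta$, the problem belongs to SZK whenever $\kappa=O(\log n)$. This covers all constants $\alpha>\beta$ and gives a polarization lemma for them. The condition is sharp for relativizing proofs: whenever it fails, the problem lies outside SZK relative to an oracle. We also extend the positive result to the trace distance and the class QSZK. Our reduction applies Richardson–Romberg extrapolation to the entropies of mixtures of the two distributions, with the imbalance of the mixture acting as the step size.

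## 1 Introduction

The class SZK of problems with statistical zero-knowledge proofs is largely studied through one complete problem, Statistical Difference (Sahai & Vadhan, 2003). An instance of $\mathrm{SD}^{\alpha,\beta}$ consists of $1^n$ and two circuits of size at most $n$, which sample distributions $P$ and $Q$ from uniform input bits. The task is to distinguish
$$\text{yes: }\ \Delta(P,Q)\ge\alpha(n),\qquad\qquad\text{no: }\ \Delta(P,Q)\le\beta(n),\tag{1}$$
where $\Delta(P,Q)=\frac12\sum_z|P(z)-Q(z)|$.

The zero-knowledge proof for (1) rests on the polarization lemma, which moves the thresholds to $1-2^{-k}$ and $2^{-k}$. This lemma requires
$$\beta<\alpha^2.\tag{2}$$
It therefore applies to the pair $(2/3,1/3)$, but not to $(0.6,0.4)$. Whether (2) can be replaced by $\beta<\alpha$ is a long-standing question, see Vadhan (1999) and Berman et al. (2019). Holenstein & Renner (2005) proved that (2) is necessary for a natural class of *oblivious* polarization methods.

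To state our answer, we set
$$\varepsilon=\alpha-\beta,\qquad \kappa=\frac{\beta(1-\alpha)}{\alpha(\alpha-\beta)}.\tag{3}$$
Condition (2) is equivalent to $\kappa<1$, and $\kappa\le1/\varepsilon$ always holds.

Our method comes from stochastic approximation. Sheshukova et al. (2025) expand the bias of averaged stochastic gradient descent in its step size and cancel the leading term by a signed combination of two runs driven by the same noise. We find the same structure in (1). Entropies of mixtures of $P$ and $Q$ expand in a step size, and one random variable determines the expansion for all step sizes. A single step size is limited by (2), while a signed combination of many is not. We prove three results.

- We reduce $\mathrm{SD}^{\alpha,\beta}$ to the SZK-complete problem Entropy Difference in time $2^{O(\kappa)}\,\mathrm{poly}(n,1/\varepsilon)$. In particular, $\mathrm{SD}^{\alpha,\beta}$ is in SZK and can be polarized for all constants $\alpha>\beta$, and for all gaps $\varepsilon=\Omega(1/\log n)$.
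- We show that the same weights work for quantum states. This removes condition (2) from the QSZK-complete problem of Watrous (2002).
- We prove that every black-box polarizer, oblivious or not, needs $2^{\Omega(\kappa)}$ queries on large domains. Hence, for inverse-polynomial gaps, $\mathrm{SD}^{\alpha,\beta}\in\mathrm{SZK}$ holds relative to every oracle if and only if $\kappa=O(\log n)$.

Section 2 reviews earlier work. Section 3 fixes the setting and analyzes a single step size. Section 4 constructs the extrapolation, and Section 5 gives the matching lower bound. The longer proofs are in the appendices.

**Notations and definitions.** We write $H$ for entropy, measured in nats, and $[N]=\{1,\dots,N\}$. The symbol $\otimes$ denotes an independent product, and $\delta_x$ is the unit mass at $x$. SZK and QSZK are classes of promise problems. Reductions are deterministic and many-one. For $|x|\le1$ we put
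$$\varphi(x)=\frac{(1+x)\ln(1+x)+(1-x)\ln(1-x)}2=\sum_{k\ge1}\frac{x^{2k}}{2k(2k-1)}.\tag{4}$$
The coefficients sum to $\varphi(1)=\ln2$, so $x^2/2\le\varphi(x)\le x^2\ln 2$.

## 2 Literature review

Sahai & Vadhan (2003) proved that Statistical Difference is SZK-complete under (2), and Goldreich & Vadhan (1999) proved that Entropy Difference is SZK-complete. The work closest to ours is Berman et al. (2019). They showed that the analogues of (1) for the Jensen–Shannon divergence and the triangular discrimination are in SZK for any inverse-polynomial gap. They deduced that $\mathrm{SD}^{\alpha,\beta}\in\mathrm{SZK}$ when $\alpha^2-\beta\ge1/\mathrm{poly}(n)$. To our knowledge, this is the widest range obtained so far. The idea of expanding the entropy of a slightly unbalanced mixture is theirs, and the underlying series appears in Topsøe (2000).

For an arbitrary inverse-polynomial gap, the problem is known to lie in $\mathrm{AM}\cap\mathrm{coAM}$ (Bhatnagar et al., 2011). Goldreich et al. (2002) connected arbitrary constant thresholds with interactive proofs in which the prover sends one bit. In the quantum setting, (2) appears in Watrous (2002), and Liu (2023) developed analogues of the results of Berman et al.

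On the negative side, Holenstein & Renner (2005) and Bouland et al. (2017) proved limits on restricted forms of polarization. Lovett & Zhang (2017) ruled out black-box entropy reversal. Our lower bound shares with theirs the step of passing to samplers that never query the same block of inputs twice.

Richardson–Romberg extrapolation with many step sizes is classical, see Pagès (2007). Pairing a polynomial approximation of $|x|$ with moment-matching priors is a standard method in nonsmooth functional estimation (Lepski et al., 1999; Cai & Low, 2011). We use both devices. From Sheshukova et al. (2025) we take the extrapolation scheme, but we do not need their Markov chain estimates.

## 3 Entropy expansion for a pair of samplable distributions

### 3.1 Setting and known reductions

We work under two assumptions on the thresholds.

**A1.** *The numbers $0\le\beta(n)<\alpha(n)\le1$ are rational and computable in time $\mathrm{poly}(n)$.*

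**A2.** *The gap satisfies $\varepsilon(n)\ge1/\mathrm{poly}(n)$.*

An instance of Entropy Difference (ED) is a pair of circuits sampling $X$ and $Y$. It is a yes instance if $H(X)\ge H(Y)+\ln2$, and a no instance if $H(Y)\ge H(X)+\ln2$. We use two published results.

**Fact 1** (Goldreich & Vadhan, 1999; Goldreich et al., 1998). *Every promise problem that reduces to ED in polynomial time belongs to SZK.*

**Fact 2** (Sahai & Vadhan, 2003). *For every problem in SZK, there is a polynomial-time algorithm that maps $(x,1^k)$ to two circuits. Their output distributions are at distance at least $1-2^{-k}$ if $x$ is a yes instance, and at most $2^{-k}$ if $x$ is a no instance.*

The proofs of these facts use the circuits, the verifier and the simulator only as subroutines. Both facts therefore hold relative to any oracle, with circuits allowed to contain oracle gates.

### 3.2 Analysis of a single step size

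For a step size $\gamma\in[-1,1]$, define
$$M_\gamma=\frac{1+\gamma}2P+\frac{1-\gamma}2Q,\qquad J(\gamma)=H(M_0)-\frac{H(M_\gamma)+H(M_{-\gamma})}2.\tag{5}$$
For dyadic $\gamma$, the mixture $M_\gamma$ can be sampled exactly by a circuit.

**Proposition 1.** *There is a random variable $\theta\in[-1,1]$, not depending on $\gamma$, such that*
$$\Delta(P,Q)=\mathsf E|\theta|,\qquad J(\gamma)=\mathsf E\,\varphi(\gamma\theta)=\sum_{k\ge1}\frac{\mathsf E[\theta^{2k}]}{2k(2k-1)}\,\gamma^{2k}.\tag{6}$$
*In particular, $0\le J(\gamma)\le\ln2$ and*
$$\Delta(P,Q)^2/2\le J(1)\le\Delta(P,Q)\ln2.\tag{7}$$

*Proof.* Let $\theta=\theta(z)=\frac{P(z)-Q(z)}{P(z)+Q(z)}$ with $z\sim M_0$. Then $\mathsf E|\theta|=\Delta(P,Q)$ and $M_\gamma=(1+\gamma\theta)M_0$. Hence
$$H(M_\gamma)=-\mathsf E\big[(1+\gamma\theta)\ln M_0(z)\big]-\mathsf E\big[(1+\gamma\theta)\ln(1+\gamma\theta)\big].$$
Averaging over $\pm\gamma$ gives (6). The bounds follow from (4) and Jensen's inequality. ∎

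**Discussion.** Proposition 1 shows where (2) comes from. A yes instance with $|\theta|\equiv\alpha$ has $J(\gamma)=\varphi(\gamma\alpha)\le\alpha^2\varphi(\gamma)$. A no instance with $|\theta|=1$ with probability $\beta$, and $\theta=0$ otherwise, has $J(\gamma)=\beta\varphi(\gamma)$. When $\beta>\alpha^2$, every nonzero step size ranks these two instances in the wrong order. The higher coefficients in (6) carry the missing information, and we now extract them.

## 4 Richardson–Romberg extrapolation

We first choose the combination of moments that the extrapolation should produce. A uniform approximation of $|x|$ would give a cost exponential in $1/\varepsilon$. To obtain $\kappa$ instead, we use a one-sided approximation whose error vanishes at $0$ and $\pm1$. For $K\ge1$ and $x\in[0,1]$, set
$$\psi_K(x)=\frac{Kx^2}{1+(K-1)x}.$$
This function is increasing and convex, and $\psi_K(x)\ge x-1/K$.

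**Proposition 2.** *Let $m\ge5$ be odd. There is a polynomial $g(x)=\sum_{k=1}^ma_kx^{2k}$ with rational coefficients, computable in time $\mathrm{poly}(m)$, such that $\sum_k|a_k|\le9^m$ and*
$$\psi_{m/5}(|x|)\le g(x)\le|x|,\qquad |x|\le1.\tag{8}$$

Let $L\ge2m$ be a power of two and let $\gamma=1/(512L)$. We use the step sizes $\gamma,2\gamma,\dots,L\gamma$. For $j\in[L]$, define
$$\Lambda_j(u)=\prod_{\substack{0\le i\le L\\ i\ne j}}\frac{u-(i\gamma)^2}{(j\gamma)^2-(i\gamma)^2}=\sum_k\Lambda_{j,k}u^k,\qquad w_j=\sum_{k=1}^m2k(2k-1)\,a_k\,\Lambda_{j,k}.$$
The Richardson–Romberg combination is
$$J^{(RR)}=\sum_{j=1}^Lw_j\,J(j\gamma).\tag{9}$$
These weights turn the first $m$ terms of (6) into $\mathsf E\,g(\theta)$ and cancel the next $L-m$ terms.

**Proposition 3.** *The weights are rational, computable in time $\mathrm{poly}(L)$, and satisfy $\sum_j|w_j|\le2^{17L}$. Moreover, for all $P$ and $Q$,*
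$$\psi_{m/5}\big(\Delta(P,Q)\big)-2^{-L}\le J^{(RR)}\le\Delta(P,Q)+2^{-L}.\tag{10}$$

Entropy is additive over independent copies. After rounding, the positive and negative terms of (9) can thus be collected into two distributions. This gives our main upper bound.

**Theorem 4.** *Assume A1. Then $\mathrm{SD}^{\alpha,\beta}$ reduces to ED in time*
$$2^{O(\kappa)}\,\mathrm{poly}(n,1/\varepsilon).$$
*The reduction uses the input circuits only as subroutines. If A2 also holds and $\kappa(n)=O(\log n)$, then $\mathrm{SD}^{\alpha,\beta}\in\mathrm{SZK}$.*

**Corollary 5.** *Let $0<\beta<\alpha<1$ be constants.*

*(a) There is a polynomial-time algorithm that maps $(P,Q,1^k)$ to circuits sampling $P',Q'$ such that*
$$\Delta(P,Q)\ge\alpha\Rightarrow\Delta(P',Q')\ge1-2^{-k},\qquad\Delta(P,Q)\le\beta\Rightarrow\Delta(P',Q')\le2^{-k}.$$

*(b) The problem $\mathrm{SD}^{\alpha,\beta}$ is SZK-complete.*

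*(c) Every problem with a two-message interactive proof of completeness $\alpha$ and soundness $\beta$, in which the prover replies with one bit, belongs to SZK.*

**Discussion.** Propositions 2 and 3 are proved in Appendix A, and Theorem 4 and Corollary 5 in Appendix B. The range $\alpha^2-\beta\ge1/\mathrm{poly}(n)$ of Berman et al. (2019) satisfies A2 and $\kappa<1$, so it is a special case. Theorem 4 also gives new cases with polynomially small thresholds. For example, it allows $\beta$ of order $\alpha^2\log n$ when $\beta\le\alpha/2$.

Part (a) is consistent with Holenstein & Renner (2005). The passage from ED back to Statistical Difference hashes the internal coins of the samplers, so the resulting polarizer is not oblivious.

We now turn to quantum states. In the problem $\mathrm{QSD}^{\alpha,\beta}$, the circuits prepare density matrices $P$ and $Q$, and $\Delta(P,Q)=\frac12\|P-Q\|_1$. We take a gate set containing the Hadamard and Toffoli gates, and define $J$ by (5) with the von Neumann entropy. Although $P$ and $Q$ need not commute, a common variable $\theta$ still exists.

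**Proposition 6.** *The conclusions of Proposition 1 hold for any density matrices $P$ and $Q$.*

**Theorem 7.** *Assume A1, A2 and $\kappa(n)=O(\log n)$. Then $\mathrm{QSD}^{\alpha,\beta}\in\mathrm{QSZK}$. In particular, this holds for all constants $\alpha>\beta$.*

Both statements are proved in Appendix C, using an integral formula of Frenkel (2023).

## 5 A matching lower bound

We show that the factor $2^{O(\kappa)}$ cannot be avoided by any black-box method. Let $N$ be a power of two and consider a table
$$f=(c,s):[N^2]\to[N]\times\{-1,1\}.$$
We call $c(r)$ the *class* of the point $r$ and $s(r)$ its *sign*. For uniform $r$, let $P_f$ be the law of $(c(r),s(r))$ and $Q_f$ the law of $(c(r),-s(r))$.

A probability measure $\mu$ on $[-1,1]$ defines a random table. First draw $\theta_1,\dots,\theta_N$ independently from $\mu$. Then, independently for each $r$, draw a uniform class $c(r)$ and a sign $s(r)$ with mean $\theta_{c(r)}$. For such a table, $\Delta(P_f,Q_f)$ concentrates around $\int|x|\,d\mu$.

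**Proposition 8.** *Suppose that $\kappa\ge216$. There are symmetric probability measures $\mu_+,\mu_-$ on $[-1,1]$ such that*
$$\int|x|\,d\mu_+\ge\alpha+\frac{\varepsilon^2}2,\qquad\int|x|\,d\mu_-\le\beta-\frac{\varepsilon^2}2,\qquad\sup_{k\ge0}\Big|\int x^k\,d(\mu_+-\mu_-)\Big|\le2^{-\kappa/72}.$$

A *$(q,\ell)$-sampler* is a randomized algorithm $S$ that makes at most $q$ adaptive queries to $f$ and outputs $\ell$ bits. Its computation is otherwise unrestricted. We write $S^f$ for its output distribution on a fixed table, and $\mathsf E_\pm$ for expectation over the table drawn from $\mu_\pm$.

**Proposition 9.** *Let $\mu_+,\mu_-$ be symmetric probability measures on $[-1,1]$ whose moments of every order differ by at most $\eta$. Then every $(q,\ell)$-sampler satisfies*
$$\big|\mathsf E_+H(S^f)-\mathsf E_-H(S^f)\big|\le2q\Big(\eta+\frac{\ell+2}{\sqrt N}\Big).$$

**Theorem 10.** *Let $\kappa\ge216$ and $N\ge6400/\varepsilon^4$. Suppose that two $(q,\ell)$-samplers $S_0,S_1$ satisfy, for every table $f$,*
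$$\Delta(P_f,Q_f)\ge\alpha\Rightarrow\Delta(S_0^f,S_1^f)\ge0.9,\qquad\Delta(P_f,Q_f)\le\beta\Rightarrow\Delta(S_0^f,S_1^f)\le0.1.\tag{11}$$
*Then*
$$q\Big(2^{-\kappa/72}+\frac{\ell+2}{\sqrt N}\Big)\ge\frac1{16}.\tag{12}$$

**Corollary 11.** *Assume A1 and A2. Then $\mathrm{SD}^{\alpha,\beta}\in\mathrm{SZK}$ holds relative to every oracle if and only if $\kappa(n)=O(\log n)$.*

**Discussion.** The proofs are in Appendix D. For thresholds bounded away from $0$ and $1$, the critical gap is of order $1/\log n$. In particular, no relativizing argument can improve the $\mathrm{AM}\cap\mathrm{coAM}$ bound to SZK for all inverse-polynomial gaps. The negative half of Corollary 11 is only an oracle separation. An unrelativized separation would imply $\mathrm P\ne\mathrm{NP}$.

## 6 Conclusion

Extrapolating entropies over many step sizes removes the condition $\beta<\alpha^2$ from Statistical Difference and from its quantum analogue. In the classical case, $\kappa=O(\log n)$ is the exact limit of relativizing proofs.

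Two questions remain. Our lower bound concerns classical queries, and we do not know whether the same limit holds for QSZK. We also have not optimized the constant in the exponent $2^{\Theta(\kappa)}$, and the present reduction is far from practical.

## A Proof of Proposition 2 and Proposition 3

For odd $m$, put $V(y)=\sin(m\arcsin y)$. Up to sign, this is the Chebyshev polynomial $T_m$, so it is an odd polynomial of degree $m$ with integer coefficients. By the recurrence $T_{k+1}=2yT_k-T_{k-1}$, the absolute values of its coefficients sum to at most $3^m$. Since $|\sin mu|\le m|\sin u|$, we also have
$$|V(y)|\le\min(1,m|y|),\qquad|y|\le1.\tag{13}$$

### A.1 Proof of Proposition 2

Define
$$F(y)=\Big(\frac{V(y)}y\Big)^2,\qquad Z=\int_0^1F,\qquad G(x)=\frac1Z\int_0^xF,\qquad g(x)=x\,G(x).$$
For $0\le y\le1/m$, we have $my\le m\arcsin y\le\pi/2$, and so $V(y)\ge2my/\pi$. Together with (13), this gives
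$$F\ge\tfrac25m^2\ \text{ on }[0,1/m],\qquad F(y)\le\bar F(y):=\min(m^2,y^{-2})\ \text{ on }[0,1].\tag{14}$$
In particular, $Z\ge2m/5\ge1$.

The polynomial $F$ is even, has degree $2m-2$, and has integer coefficients whose absolute values sum to at most $9^m$. Hence $g$ has the stated form and coefficient bound. Since $0\le G\le1$ on $[0,1]$, the upper bound in (8) holds.

Let $K=m/5$. For the lower bound, we claim that
$$(1-x)\int_0^xF\ \ge\ Kx\int_x^1F,\qquad0\le x\le1.\tag{15}$$

- If $x\ge1/m$, then by (14) the left side is at least $2K(1-x)$. The right side is at most $Kx(1/x-1)=K(1-x)$.
- If $x\le1/m$, the left side is at least $\frac25m^2x(1-x)$. Since $\bar F$ is nonincreasing, $\int_x^1\bar F\le(1-x)\int_0^1\bar F\le2m(1-x)$. So the right side is at most $\frac25m^2x(1-x)$.

Dividing (15) by $Z$ gives $(1-x)G(x)\ge Kx(1-G(x))$, that is, $G(x)\ge Kx/(1+(K-1)x)$. Thus $g\ge\psi_K$ on $[0,1]$, and (8) follows because $g$ is even. ∎

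### A.2 Proof of Proposition 3

Rationality and computability follow from the definition of $w_j$. Write $\tau=L\gamma=2^{-9}$ and note that $L\ge16$.

*Size of the weights.* For $j\in[L]$,
$$\prod_{0\le i\le L,\ i\ne j}|j^2-i^2|=\frac{(L-j)!\,(L+j)!}2\ge\frac{(L!)^2}2\ge\frac12\Big(\frac Le\Big)^{2L}.$$
On the complex circle $|u|=\tau^2$, each of the $L$ factors in the numerator of $\Lambda_j$ has modulus at most $2L^2\gamma^2$. Therefore $|\Lambda_j(u)|\le2(2e^2)^L\le2\cdot16^L$ on this circle. Cauchy's estimate gives $|\Lambda_{j,k}|\le2\cdot16^L\tau^{-2k}$. Using $2m\le L$ and $2L^3\le4^L$, we obtain
$$W:=\sum_j|w_j|\le L\cdot4m^2\,9^m\cdot2\cdot16^L\tau^{-2m}\le2L^3\,48^L\tau^{-L}\le(256/\tau)^L=2^{17L}.$$

*Bias.* For $1\le k\le L$, the polynomial $u^k$ vanishes at the node $0$. Lagrange interpolation thus gives $u^k=\sum_{j=1}^L(j\gamma)^{2k}\Lambda_j(u)$. Comparing coefficients, we get
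$$\sum_{j=1}^Lw_j(j\gamma)^{2k}=\begin{cases}2k(2k-1)a_k,&1\le k\le m,\\0,&m<k\le L.\end{cases}$$
Substituting this into (4), we find for $|x|\le1$ that
$$\Big|\sum_jw_j\varphi(j\gamma x)-g(x)\Big|\le W\sum_{k>L}\frac{\tau^{2k}}{2k(2k-1)}\le W\tau^{2L}\le2^{-L}.$$
The same variable $\theta$ serves all step sizes in (6), so $|J^{(RR)}-\mathsf E\,g(\theta)|\le2^{-L}$. Finally, (8) and Jensen's inequality give $\psi_{m/5}(\mathsf E|\theta|)\le\mathsf E\,g(\theta)\le\mathsf E|\theta|$. This proves (10). ∎

## B Proof of Theorem 4 and Corollary 5

### B.1 Proof of Theorem 4

*Parameters.* Let $m$ be the smallest odd integer with $m\ge10\kappa+5$, and put $K=m/5\ge2\kappa+1$. Let $L$ be the smallest power of two with $L\ge2m$ and $2^{-L}\le\varepsilon^2/16$. Then $L=O(\kappa+\log(2/\varepsilon))$.

Since $\beta(1-\alpha)=\kappa\alpha\varepsilon$,
$$\psi_K(\alpha)-\beta=\frac{(K-\kappa)\,\alpha\varepsilon}{1+(K-1)\alpha}\ge\frac{\alpha\varepsilon}2\ge\frac{\varepsilon^2}2.$$
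Set $t=\beta+\varepsilon^2/4$. By (10),
$$J^{(RR)}-t\ge\tfrac3{16}\varepsilon^2\ \text{ on yes instances},\qquad J^{(RR)}-t\le-\tfrac3{16}\varepsilon^2\ \text{ on no instances}.\tag{16}$$

*Construction.* Let $R=\lceil16(L+1)/\varepsilon^2\rceil$ and $n_j=\lfloor Rw_j\rfloor$ for $j\in[L]$. Compute an integer $n_0\ge0$ with $|n_0\ln2-2Rt|\le1$. Put
$$A=M_0\otimes M_0,\qquad B_j=M_{j\gamma}\otimes M_{-j\gamma},$$
so that $H(A)-H(B_j)=2J(j\gamma)$. These distributions can be sampled exactly, since $j\gamma$ is dyadic. With $U$ denoting a uniform bit, define
$$X=\bigotimes_{j\in[L]:\,n_j>0}A^{\otimes n_j}\otimes\bigotimes_{j\in[L]:\,n_j<0}B_j^{\otimes|n_j|},$$
$$Y=\bigotimes_{j\in[L]:\,n_j>0}B_j^{\otimes n_j}\otimes\bigotimes_{j\in[L]:\,n_j<0}A^{\otimes|n_j|}\otimes U^{\otimes n_0}.$$

*Correctness.* By additivity of entropy,
$$H(X)-H(Y)=2\sum_{j=1}^Ln_jJ(j\gamma)-n_0\ln2.$$
Since $0\le J\le1$, this differs from $2R(J^{(RR)}-t)$ by at most $2L+1$. By (16), the latter is at least $6(L+1)$ on yes instances and at most $-6(L+1)$ on no instances. Hence $(X,Y)$ is an instance of ED with the correct answer.

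*Cost.* The construction uses $O(R\,2^{17L})=2^{O(\kappa)}\mathrm{poly}(1/\varepsilon)$ copies of the input circuits, which gives the stated running time. The last assertion of the theorem follows from Fact 1. ∎

### B.2 Proof of Corollary 5

By moving the thresholds slightly towards each other, we may assume that they are rational. Theorem 4 then gives $\mathrm{SD}^{\alpha,\beta}\in\mathrm{SZK}$. Applying Fact 2 to this problem gives (a). Applying it to an arbitrary problem in SZK, with a large constant $k$, gives (b).

For (c), we use a reduction in the spirit of Goldreich et al. (2002). Let $p_a(u)$ be the probability that the verifier sends $u$ and would accept the reply $a\in\{0,1\}$. The best prover succeeds with probability $v=\sum_u\max(p_0(u),p_1(u))$.

For $b\in\{0,1\}$, define a sampler as follows. Draw the verifier's coins, obtaining a message $u$, and draw uniform bits $a,e$. If the verifier would reject $a$, output $\bot$. Otherwise, output $(0,u,a\oplus b)$ if $e=0$, and $(1,b)$ if $e=1$. The two resulting distributions are at distance
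$$\frac14\sum_u|p_0(u)-p_1(u)|+\frac14\sum_u\big(p_0(u)+p_1(u)\big)=\frac v2.$$
The problem thus reduces to $\mathrm{SD}^{\alpha/2,\beta/2}$, and hence to ED. ∎

## C Proof of Proposition 6 and Theorem 7

For a Hermitian matrix $X$, let $X_+$ be its positive part. We use two published results.

**Fact 3** (Frenkel, 2023, in the form given by Hirche & Tomamichel, 2024). *For density matrices $\rho,\sigma$, the relative entropy $D(\rho\|\sigma)=\operatorname{Tr}\rho(\ln\rho-\ln\sigma)$ satisfies*
$$D(\rho\|\sigma)=\int_1^\infty\Big(\frac{\operatorname{Tr}(\rho-t\sigma)_+}t+\frac{\operatorname{Tr}(\sigma-t\rho)_+}{t^2}\Big)dt.$$

**Fact 4** (Ben-Aroya et al., 2010; Watrous, 2002, 2009). *Let QED be the version of ED for states prepared by quantum circuits, with the von Neumann entropy. Every promise problem that reduces to QED in polynomial time belongs to QSZK.*

### C.1 Proof of Proposition 6

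Let $B=(P-Q)/2$. Then $M_\gamma=M_0+\gamma B$, $\operatorname{Tr}B=0$ and $-M_0\preceq B\preceq M_0$. The function
$$u(x)=\operatorname{Tr}(B-xM_0)_+=\max_{0\preceq\Pi\preceq I}\operatorname{Tr}\Pi(B-xM_0)$$
is convex. It equals $0$ for $x\ge1$ and $-x$ for $x\le-1$. Its distributional second derivative is therefore the law of a random variable $\theta\in[-1,1]$, and $u(x)=\mathsf E(\theta-x)_+$. Taking $x=-1$ shows that $\mathsf E\theta=0$.

It follows that, for all real $a$ and $b$,
$$\operatorname{Tr}(aM_0+bB)_+=\mathsf E(a+b\theta)_+.\tag{17}$$
For $b>0$ this is a rescaling, and for $b=0$ it is immediate. For $b<0$ it follows from $\operatorname{Tr}X_+=\operatorname{Tr}X+\operatorname{Tr}(-X)_+$. Taking $a=0$ and $b=\pm1$ gives $\Delta(P,Q)=\|B\|_1=\mathsf E|\theta|$.

For $v\ge0$, direct integration gives
$$\int_1^\infty\Big(\frac{(v-t)_+}t+\frac{(1-tv)_+}{t^2}\Big)dt=v\ln v-v+1.$$
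Apply Fact 3, identity (17) and Tonelli's theorem with $v=1+\gamma\theta$. This yields
$$D(M_\gamma\|M_0)=\mathsf E\big[(1+\gamma\theta)\ln(1+\gamma\theta)\big].$$
Since $M_\gamma+M_{-\gamma}=2M_0$, we conclude that
$$J(\gamma)=\tfrac12D(M_\gamma\|M_0)+\tfrac12D(M_{-\gamma}\|M_0)=\mathsf E\,\varphi(\gamma\theta).\qquad∎$$

### C.2 Proof of Theorem 7

Appendices A.2 and B.1 use only the representation (6), additivity of entropy, and the ability to prepare dyadic mixtures. The first holds by Proposition 6, and the second holds for tensor products of states. For the third, prepare both states, swap them conditionally on a suitably biased classical bit, and discard that bit and one register. The same construction therefore reduces $\mathrm{QSD}^{\alpha,\beta}$ to QED in polynomial time, and Fact 4 applies. ∎

## D Proof of the lower bound

### D.1 Proof of Proposition 8

Let $m$ be the largest odd integer with $m\le\kappa/72$. Then $m\ge3$ and $m+3\ge\kappa/72$.

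*Step 1: matching moments.* Put $x_j=\sin\frac{(2j-1)\pi}{2m}$ for $1\le j\le(m+1)/2$. These points increase, lie in $(1/m,1]$, and satisfy $V(x_j)=(-1)^{j-1}$. For $0<a\le1/m$, define
$$\lambda_j=\frac a{x_j}\prod_{i\ne j}\frac{a^2-x_i^2}{x_j^2-x_i^2}.$$
Lagrange interpolation in the variable $x^2$ gives
$$p(a)=\sum_j\lambda_j\,p(x_j)\quad\text{for every odd polynomial }p\text{ of degree at most }m.\tag{18}$$
Since $a<x_1$, the sign of $\lambda_j$ is $(-1)^{j-1}$. Taking $p=V$ and using (13), we get $\sum_j|\lambda_j|=V(a)\le ma$.

Consider the positive measures
$$\sigma_+=\delta_a+\sum_{j\text{ even}}\frac{a|\lambda_j|}{x_j}\,\delta_{x_j},\qquad\sigma_-=\sum_{j\text{ odd}}\frac{a|\lambda_j|}{x_j}\,\delta_{x_j}.$$
By (18), their moments of orders $2,4,\dots,m+1$ agree. Each has mass at most $1+m^2a^2\le2$. Also $\int x\,d\sigma_+\ge a$ and $\int x\,d\sigma_-\le ma^2$.

Push $\sigma_\pm/2$ forward by $x\mapsto x/2$, add an atom at $0$ to reach total mass one, and symmetrize. This gives symmetric probability measures $\nu_\pm$ on $[-1/2,1/2]$ with
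$$\int|x|\,d\nu_+\ge\frac a4,\qquad\int|x|\,d\nu_-\le\frac{ma^2}4.\tag{19}$$
Their moments agree up to order $m+2$. All higher moments differ by at most $2^{-(m+3)}\le2^{-\kappa/72}$.

*Step 2: the case $\beta\le\varepsilon$.* Here $\varepsilon\ge\alpha/2$, so $\kappa\le2\beta/\alpha^2$ and $m\alpha^2\le\beta/36$. Take $a=8\alpha$, which satisfies $ma\le1$, and let $\mu_\pm=\nu_\pm$. By (19),
$$\int|x|\,d\mu_+\ge2\alpha\ge\alpha+\varepsilon,\qquad\int|x|\,d\mu_-\le16m\alpha^2\le\beta/2.$$
This suffices, because $\beta\ge36m\alpha^2\ge\varepsilon^2$.

*Step 3: the case $\beta>\varepsilon$.* Let $b=\beta-\varepsilon$ and $a=12\varepsilon/(1-b)$. Since $\kappa\le(1-\alpha)/\varepsilon\le(1-b)/\varepsilon$, we have $ma\le1/6$. Set
$$\mu_\pm=\frac b2(\delta_{-1}+\delta_1)+(1-b)\nu_\pm.$$
The moment differences do not increase, and (19) gives
$$\int|x|\,d\mu_+\ge b+3\varepsilon=\alpha+\varepsilon,\qquad\int|x|\,d\mu_-\le b+3\varepsilon\,ma\le\beta-\frac\varepsilon2.\qquad∎$$

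### D.2 Proof of Proposition 9

*Step 1: removing collisions.* Let $\tilde S$ run $S$, but stop with a new output symbol $\bot$ as soon as two distinct queried points have the same class. Let $p(f)$ be the probability of this event over the coins. Given $\theta_1,\dots,\theta_N$, the answers to distinct queries are independent and have uniform classes. Hence $\mathsf E_\pm p(f)\le q^2/N$.

Fix $f$, and let $Y,\tilde Y$ be the outputs of $S,\tilde S$ on the same coins. Then $H(Y\mid\tilde Y)\le\ell\,p(f)$. Also, $H(\tilde Y\mid Y)$ is at most the binary entropy of $p(f)$, which is at most $2\sqrt{p(f)}$. By Jensen's inequality,
$$\mathsf E_\pm\big|H(S^f)-H(\tilde S^f)\big|\le(\ell+2)\,\mathsf E_\pm\sqrt{p(f)}\le\frac{(\ell+2)q}{\sqrt N}.\tag{20}$$

*Step 2: dependence on one class.* Fix $j\in[N]$ and let $I=c^{-1}(j)$. Let $\mathcal G_j$ consist of the whole table $c$ and all signs outside $I$, and hold $\mathcal G_j$ fixed. Write $s_i=s(i)$ for $i\in I$.

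For fixed coins, whether $\tilde S$ queries a point of $I$, and which such point it queries first, does not depend on the signs in $I$. Let $\pi_j$ be the probability that it queries $I$ at all. A query to a second point of $I$ produces $\bot$ regardless of that point's sign. Therefore
$$\tilde S^f(y)=b_y+\sum_{i\in I}v_{y,i}(s_i).$$
Here $b_y\ge0$ is the probability of producing $y$ without querying $I$. The term $v_{y,i}(s_i)\ge0$ is the probability that $i$ is the first point of $I$ queried and the output is $y$.

Put
$$A_y=b_y+\sum_i\frac{v_{y,i}(1)+v_{y,i}(-1)}2,\qquad d_{y,i}=\frac{v_{y,i}(1)-v_{y,i}(-1)}2.$$
Then $\sum_i|d_{y,i}|\le A_y$ and $\sum_{y,i}|d_{y,i}|\le\pi_j$. Discard the outputs with $A_y=0$, which never occur, and set $z_y=\sum_id_{y,i}s_i/A_y$. We obtain $\tilde S^f(y)=A_y(1+z_y)$, and so
$$H(\tilde S^f)=-\sum_yA_y(1+z_y)\ln A_y-\sum_yA_y(1+z_y)\ln(1+z_y).\tag{21}$$

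Now draw $\theta_j$ from $\mu_+$ or $\mu_-$, and then draw the signs $s_i$ independently with mean $\theta_j$. For $T\subseteq I$, the expectation of $\prod_{i\in T}s_i$ is the moment of order $|T|$ of the chosen measure.

The first sum in (21) is affine in the signs. Both measures have mean zero, so its expectation is the same in the two cases. By Lemma 12 below, the second sum is a multilinear polynomial whose coefficients have total absolute value at most $2\sum_{y,i}|d_{y,i}|\le2\pi_j$. The two conditional expectations of $H(\tilde S^f)$ thus differ by at most $2\eta\pi_j$.

*Step 3: hybrids.* For $0\le j\le N$, let hybrid $j$ draw $\theta_1,\dots,\theta_j$ from $\mu_+$ and the remaining parameters from $\mu_-$. In hybrids $j-1$ and $j$, the variable $\mathcal G_j$ has the same law and is independent of $\theta_j$. Each new query has class $j$ with probability $1/N$, so $\mathsf E\pi_j\le q/N$.

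By Step 2, the expectations of $H(\tilde S^f)$ in consecutive hybrids differ by at most $2\eta q/N$. Summing over $j$ and applying (20) twice proves the proposition. ∎

**Lemma 12.** *For a function $F$ on $\{-1,1\}^I$, let $\|F\|_*$ be the sum of the absolute values of the coefficients of its multilinear expansion. If $\|z\|_*\le1$, then*
$$\|(1+z)\ln(1+z)\|_*\le2\|z\|_*.$$

*Proof.* On the cube, a product of two monomials is a monomial. So the norm $\|\cdot\|_*$ is submultiplicative, and it dominates the supremum norm. The series
$$(1+x)\ln(1+x)=x+\sum_{k\ge2}\frac{(-x)^k}{k(k-1)}$$
converges absolutely on $[-1,1]$. The norm in question is therefore at most $\|z\|_*+\sum_{k\ge2}\frac{\|z\|_*^k}{k(k-1)}\le2\|z\|_*$. ∎

### D.3 Proof of Theorem 10

Take $\mu_\pm$ from Proposition 8. Given $\theta_1,\dots,\theta_N$, the distribution $P_f$ is the empirical measure of $N^2$ independent samples from $\bar P(j,s)=(1+s\theta_j)/(2N)$. By the Cauchy–Schwarz inequality,
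$$\mathsf E\,\Delta(P_f,\bar P)\le\frac1{2N}\sum_{j,s}\sqrt{\bar P(j,s)}\le\frac1{\sqrt{2N}}.$$
The same bound holds for $Q_f$ and $\bar Q(j,s)=\bar P(j,-s)$. Moreover, $\Delta(\bar P,\bar Q)=N^{-1}\sum_j|\theta_j|$ has standard deviation at most $1/(2\sqrt N)$. Hence
$$\mathsf E_\pm\Big|\Delta(P_f,Q_f)-\int|x|\,d\mu_\pm\Big|\le\frac2{\sqrt N}.$$
By Markov's inequality, a table drawn from $\mu_+$ is a yes instance, and a table drawn from $\mu_-$ is a no instance, each except with probability at most $4/(\varepsilon^2\sqrt N)\le1/20$.

Let $\bar S$ run one of $S_0,S_1$, chosen uniformly, and put
$$J_f=H(\bar S^f)-\tfrac12H(S_0^f)-\tfrac12H(S_1^f)\in[0,\ln2].$$
By (7) and (11), we have $J_f\ge0.405$ on yes instances and $J_f\le0.07$ on no instances. Therefore
$$\mathsf E_+J_f-\mathsf E_-J_f\ge0.95\cdot0.405-0.07-0.05\ln2>\frac14.$$
Proposition 9, applied to $\bar S$, $S_0$ and $S_1$, bounds the same difference by $4q\big(2^{-\kappa/72}+(\ell+2)/\sqrt N\big)$. This gives (12). ∎

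### D.4 Proof of Corollary 11

If $\kappa(n)=O(\log n)$, then Theorem 4 and Fact 1 apply relative to every oracle.

Otherwise, there is an infinite set $\mathcal N$ along which $\kappa(n)/\log n\to\infty$. For $n\in\mathcal N$, let $N=2^{\lfloor n^{1/3}\rfloor}$. Reserve a separate block of the oracle, indexed by $n$ in binary, for the bits of a table $f_n$. For large $n$, the distributions $P_{f_n}$ and $Q_{f_n}$ are sampled by fixed oracle circuits of size at most $n$. Call the resulting instance $x_n$.

Enumerate all clocked polynomial-time oracle algorithms, viewed as candidates for the reduction in Fact 2 with $k=4$. We defeat them one at a time, fixing finitely many oracle bits at each stage.

Given a candidate, choose a large $n\in\mathcal N$ whose block is untouched, and regard all other unfixed bits as zero. Running the candidate on $x_n$ and evaluating its two output circuits defines two $(q,\ell)$-samplers for $f_n$. Here $q,\ell\le\mathrm{poly}(n)$, after encoding outputs at a fixed length and giving malformed circuits a default output.

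For large $n\in\mathcal N$, we have $\kappa\ge216$, and A2 gives $N\ge6400/\varepsilon^4$. At the same time, the left side of (12) tends to zero along $\mathcal N$. By Theorem 10, some table $f_n$ violates (11). Fix this table, together with the finitely many other oracle bits that the samplers can read. The instance $x_n$ then satisfies the promise, and the candidate fails on it.

Relative to the resulting oracle, $\mathrm{SD}^{\alpha,\beta}$ has no reduction of the kind guaranteed by Fact 2. It is therefore not in SZK. ∎
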